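\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathsf M}
\newcommand{\V}{\mathsf V}
\newcommand{\Z}{\mathsf Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ext}{\operatorname{Ext}}

\title[Curved analogs of nonlinear operators]{Curved analogs of nonlinear conformally invariant operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

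\begin{document}

\begin{abstract}
We prove that, in odd dimensions, every conformally invariant polynomial
differential operator on tensor and spinor fields on flat space extends to a
natural conformally covariant operator on all Riemannian manifolds. The order,
the degree and the conformal weights are arbitrary. In particular, every
conformally invariant polynomial action extends to a Weyl invariant one. In even
dimensions, we show that the obstruction at the critical order disappears for
nonlinear operators, except possibly for an explicit discrete set of bundles.
The proofs rest on a Lefschetz property of the obstruction groups.
\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and formulation of the main results}\label{intro}

The GJMS-operators $P_{2N}(g)$ of \cite{GJMS} extend the powers $\Delta^N$ of the
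Euclidean Laplacian to Riemannian manifolds of dimension $n\ge 3$ in such a way that
\[
e^{(\frac n2+N)\varphi}P_{2N}(e^{2\varphi}g)(u)=P_{2N}(g)(e^{(\frac n2-N)\varphi}u).
\]
They answer the first case of a basic question of conformal geometry: which
conformally invariant operators on flat space have a {\em curved analog}?

For $\Delta^N$, the answer depends on the parity of $n$. For odd $n$, a curved analog
exists for all $N$. For even $n$, it exists only if $2N\le n$ (\cite{G-non},
\cite{GH}). The obstruction is visible in Juhl's explicit formulas \cite{Juhl}. For
instance, $P_6$ contains the Bach tensor with a coefficient which has a pole at $n=4$.
For {\em linear} operators between irreducible bundles, the work of Eastwood and Rice
\cite{ER} and of Eastwood and Slov\'ak \cite{ES} shows that curved analogs always
exist, with the possible exception of the so-called long operators in even dimensions.

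Much less is known about {\em nonlinear} operators. Invariants of densities on the
sphere were studied by Eastwood and Graham \cite{EG}. The ambient metric and tractor
calculus yield large classes of curved invariants (\cite{FG}, \cite{BEG},
\cite{Gover}, \cite{Alex}), and Kroeske \cite{Kroeske} constructed bilinear pairings
away from excluded weights. Case, Lin and Yuan \cite{CLY} found curved analogs of the
bilinear operators on densities of Ovsienko and Redou \cite{OR}; in even dimensions,
their construction stops at order $n$. For later developments see \cite{CY} and
\cite{Case}. In physics, the same problem appears as the question whether conformal
invariance implies Weyl invariance (\cite{KM}, \cite{FLP}).

In this paper, we solve the problem in odd dimensions, and we solve it in even
dimensions outside an explicit discrete set of bundles. In order to state the results,
we fix some terminology.

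Manifolds are oriented, and spin if necessary. An {\em irreducible bundle} is given by
an irreducible complex representation of $Spin(n)$ and a weight $w\in\CC$. Under
$g\mapsto e^{2\varphi}g$, the components of its sections in orthonormal frames are
multiplied by $e^{w\varphi}$. Let $E_1,\dots,E_d$ and $E$ be such bundles, with weights
$w_1,\dots,w_d$ and $w$. We call the $E_i$ the {\em sources} and $E$ the {\em target}.
A $d$-linear differential operator
\[
D(g):\Gamma(E_1)\times\dots\times\Gamma(E_d)\to\Gamma(E)
\]
is {\em natural} if it is given by a universal $Spin(n)$-equivariant polynomial in the
covariant derivatives of the curvature and of its arguments. It is {\em covariant} if
\begin{equation}\label{covar}
D(e^{2\varphi}g)(e^{w_1\varphi}f_1,\dots,e^{w_d\varphi}f_d)
=e^{w\varphi}D(g)(f_1,\dots,f_d)
\end{equation}
for all $g$ and $\varphi$. An operator on $(\R^n,g_0)$ is {\em invariant} if it is
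equivariant for the Lie algebra $\g=\mathfrak{so}(n+2,\CC)$ of complex conformal
vector fields. A {\em curved analog} of an invariant operator $D_0$ is a natural
covariant operator $D$ with $D(g_0)=D_0$. Polynomial operators reduce to multilinear
ones by polarization.

The first main result is the following.

\begin{thm}\label{main-A} Let $n\ge3$ be odd. Then every invariant multilinear
differential operator between irreducible bundles on $\R^n$ has a curved analog.
\end{thm}

We actually prove more. Let $\HH$ be the bundle of trace-free symmetric $2$-tensors of
weight $0$. Its sections $h$ are the infinitesimal deformations of the conformal
structure. Suppose that all terms of a natural covariant operator $D$ have degree at
least $j$ in the curvature. Then the coefficient of $t^j$ in $D(g_0+th)$ is an
invariant operator which
\begin{equation}\label{leading}
\parbox{0.8\textwidth}{is homogeneous of degree $j$ in $h$, is linear in each $f_i$,
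and does not change if an element of the image of the conformal Killing operator is
added to $h$.}
\end{equation}
We call it the {\em leading term} of $D$.

\begin{thm}\label{main-B} Let $n\ge3$ be odd, and let $d,j\ge0$. Then every invariant
operator with the properties \eqref{leading} is the leading term of a natural
covariant operator.
\end{thm}

Theorem \ref{main-A} is the case $j=0$. Theorem \ref{main-B} reduces the classification
of {\em all} natural covariant operators in odd dimensions to a problem on flat space.
For $d=0$, it concerns conformally covariant tensors; for scalars, this case is
contained in \cite{BEG}.

In even dimensions, we have to exclude certain bundles. Each finite-dimensional
irreducible $\g$-module $F$ determines a Bernstein-Gelfand-Gelfand complex on bundles
$E_0(F),\dots,E_n(F)$. For $F=\CC$, this is the de Rham complex. We call the irreducible
components of the $E_k(F)$ {\em BGG-bundles}, and we call $E_0(F)$ {\em initial}. An
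irreducible bundle is {\em generic} if it is not the source of a non-zero invariant
linear operator of positive order with irreducible target. For a fixed representation
of $Spin(n)$, the weights which give BGG-bundles or non-generic bundles form a discrete
set.

\begin{thm}\label{main-C} Let $n\ge3$ be arbitrary. The conclusions of Theorems
\ref{main-A} and \ref{main-B} hold in each of the following cases.
\begin{itemize}
\item[(a)] One of the sources is generic.
\item[(b)] One of the sources is not a BGG-bundle, and a second source is not initial.
\end{itemize}
\end{thm}

Note that there is no bound on the order. In particular, Theorem \ref{main-C} applies
beyond the order at which the ambient metric is obstructed. We emphasize two
consequences.

\begin{corr}\label{densities} In every dimension $n\ge3$, every invariant polynomial
differential operator on densities whose weights are not non-negative integers has a
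curved analog.
\end{corr}

The GJMS-operators of order $2N>n$ would act on densities of weight $N-\frac n2$.
Hence, for even $n$, the positive integers cannot be admitted.

\begin{corr}\label{actions} Let $S$ be an invariant polynomial local functional, without
constant term, of compactly supported sections of finitely many irreducible bundles on
$\R^n$. Assume that $n\ge 3$ is odd, or that $n\ge4$ is even and none of the bundles is
a BGG-bundle. Then $S$ is the value at $g_0$ of a natural functional which is invariant
under all conformal changes of all metrics.
\end{corr}

We briefly describe the method. One tries to correct a flat operator by terms of
increasing degree in the curvature. The obstructions lie in Lie algebra cohomology
groups. In the situation of Theorem \ref{main-C}, these groups vanish. For Theorem
\ref{main-B}, we prove instead that they are spanned by explicit classes which extend
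to curved manifolds, and that exterior multiplication by $d\varphi$ is injective on
them. Together, these two facts force every obstruction to vanish, unless the target is
the last bundle of a BGG-complex. That case is reduced to the previous one by varying
the metric and integrating by parts.

The cohomological treatment of conformal variations goes back to \cite{BPB}, and the
elimination of the higher derivatives of $\varphi$ is familiar from \cite{Boul} and
\cite{FG}. The passage between BGG-bundles and tractor-valued forms is that of
\cite{CSS} and \cite{CD}.

The paper is organized as follows. Section \ref{complex} sets up the obstruction theory.
Section \ref{verma} collects the representation theory which we use. In Section
\ref{groups}, we determine the obstruction groups for odd $n$. Section \ref{odd}
contains the proof of Theorems \ref{main-A} and \ref{main-B}, and Section \ref{even}
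that of Theorem \ref{main-C}. In Section \ref{comments}, we derive the corollaries and
describe what remains open. An appendix verifies the required facts about Verma modules.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The variation complex}\label{complex}

In this section, $n\ge3$ is arbitrary.

\subsection{Notation}

We write $\g=\g_-\oplus\g_0\oplus\g_+$. Here $\g_-$ consists of the translations, with
basis $P_a$, $\g_0$ is spanned by the rotations and the dilation, and $\g_+$ consists of
the special conformal vector fields, with dual basis $K^a$. Let
$\mathfrak p=\g_0\oplus\g_+$. Unless stated otherwise, $\g$-modules are semisimple under
$\g_0$ and graded by the dilation, with finite-dimensional homogeneous parts and with
degrees bounded below. The $P_a$ raise the degree by one, and the $K^a$ lower it by one.

We use the same letter for a finite-dimensional $\mathfrak p$-module and for the
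associated bundle. Besides irreducible bundles, we only need the bundles
$\Lambda^k\otimes F$ of $k$-forms with values in the tractor bundle of a
finite-dimensional $\g$-module $F$. A metric splits such a bundle into irreducible
bundles. A conformal change acts on it through the weights and through the action of
$d\varphi$, regarded as an element of $\g_+$. Covariance is understood accordingly.

The linear functionals on the finite jets at $0\in\R^n$ of sections of $E$ form the
generalized Verma module
\[
\M(E)=U(\g)\otimes_{U(\mathfrak p)}E^*.
\]
It is free over $U(\g_-)$. For irreducible $E$, it is simple if and only if $E$ is
generic. For a $\g$-module $X$, we set
\begin{equation}\label{ext}
H^p(X;E)=H^p(\g_+,X\otimes E)^{\g_0}=\Ext^p_{(\g,\g_0)}(\M(E),X);
\end{equation}
the second equality is Shapiro's lemma. Let
\[
\V\subset\M(\HH)
\]
be the submodule of functionals which vanish on the image of the conformal Killing
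operator. For given sources, we abbreviate $\M=\M(E_1)\otimes\dots\otimes\M(E_d)$. Then
$H^0(S^j\V\otimes\M;E)$ is the space of invariant operators with the properties
\eqref{leading}.

\subsection{The complex and its filtration}

Let $\C^p=\C^p(E_1,\dots,E_d;E)$ be the space of natural $E$-valued operators
\[
c(g;f_1,\dots,f_d;\varphi_1,\dots,\varphi_p)
\]
which are linear in each $f_i$, are alternating multilinear in the functions
$\varphi_i$, involve only their differentials, and are covariant under constant
rescalings of $g$. The abelian Lie algebra of functions acts on operators by
infinitesimal conformal variation. Let $\delta:\C^p\to\C^{p+1}$ be the corresponding
Chevalley-Eilenberg differential. The kernel of $\delta$ in $\C^0$ is the space of
natural covariant operators, since the infinitesimal form of \eqref{covar} can be
integrated along $e^{2t\varphi}g$.

As usual, we replace $\varphi_1,\dots,\varphi_p$ by one odd variable $\varphi$. We use
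the following generators.
\begin{itemize}
\item The space $\mathsf R$ of linear functionals on the jets of symmetric $2$-tensors
which vanish on all $\mathcal L_\xi g_0$. It is spanned by the derivatives of the
linearized curvature. We lift it equivariantly to linear combinations of covariant
derivatives of the curvature.
\item The components $\upsilon_a$ of $d\varphi$.
\item The space $\mathsf U$ of symmetrized derivatives $\nabla^k\varphi$ with $k\ge2$.
\item The symmetrized derivatives of $f_i$, which span $\M(E_i)$.
\end{itemize}
Normal coordinates show that these generators are free (\cite{Epstein}; see also
Chapter 8 of \cite{FG}). Thus
\[
\C=\big(S(\mathsf R)\otimes\Lambda(\mathsf U)\otimes\Lambda(\upsilon)
\otimes\M\otimes E\big)^{\g_0}.
\]
By homogeneity, each $\C^p$ is finite-dimensional, and the terms with undifferentiated
$\varphi$ cancel in $\delta c$. We drop these terms and regard $\delta$ as a derivation.

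Let $I$ be the ideal generated by $\mathsf R$ and $\mathsf U$, and let $\F^j\subset\C$
be the subspace of cochains with coefficients in $I^j$. The Ricci identity gives
$\nabla I\subset I$. Moreover, $\delta I\subset I$. Indeed, by homogeneity, a term
outside $I$ could only arise from $\delta\nabla^2\varphi$. But the variation of
$\nabla^2\varphi_2$ in the direction $\varphi_1$ is symmetric in $\varphi_1$ and
$\varphi_2$, so that its alternation vanishes. Hence $\F^j$ is a filtration by
subcomplexes. We set $\gr^j=\F^j/\F^{j+1}$.

\begin{prop}\label{graded} The space
\begin{equation}\label{sub}
\big(S^j\V\otimes\Lambda(\upsilon)\otimes\M\otimes E\big)^{\g_0}
\end{equation}
is a subcomplex of $\gr^j$ with the differential $\sum\upsilon_aK^a$. Its inclusion
induces isomorphisms
\[
H^p(S^j\V\otimes\M;E)\cong H^p(\gr^j).
\]
\end{prop}

\begin{proof} The differential of $\gr^j$ is the sum of a part $\delta'$ which preserves
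the number of factors $\upsilon$ and of terms which increase this number. The derivation
$\delta'$ vanishes on all generators except those in $\mathsf R$, where it is the map
\[
\mathsf R\to\mathsf U,\qquad \ell\mapsto\ell(2\varphi g_0).
\]
This map is onto, since the linearized Schouten tensor of $2\varphi g_0$ is
$-\partial^2\varphi$. Its kernel is $\V$. Thus $\delta'$ is a Koszul differential, and
its cohomology is \eqref{sub}.

Next, let $K\in\g_+$. Then $\mathcal L_Kg_0=2\varphi_Kg_0$ with a linear function
$\varphi_K$. The flow of $K$ fixes the origin and the tangent space there. Hence the
value at the origin of a natural tensor has vanishing variation under this flow. For
$g=g_0+h$, that variation is the sum of the conformal variation in the direction
$\varphi_K$ and of the variation $(K\cdot h,K\cdot f_i)$ given by the action of $\g$,
where $K\cdot h=\mathcal L_Kh-2\varphi_Kh$. We apply this identity at $h=0$ to the
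generators in $\M(E_i)$, and to first order in $h$ to the generators in $\V$. All elements
of $I$ vanish for $h=0$ and $\varphi=\varphi_K$. So $I$ does not contribute in the first
case, and $I^2$ does not contribute in the second. It follows that the differential acts
on these generators by $\sum\upsilon_aK^a$, if $\g_+$ is identified with the covectors
by $K\mapsto d\varphi_K$.

Thus \eqref{sub} is a subcomplex. The filtration by the number of factors $\upsilon$ is
finite, and the inclusion is a quasi-isomorphism on its graded pieces. This proves the
assertion.
\end{proof}

\subsection{Strictness}

We call $\C$ {\em strict} if the following holds for all $j$: whenever $v\in\C^0$
satisfies $\delta v\in\F^j$, the class $[\delta v]\in H^1(\gr^j)$ vanishes. For $j=0$,
this is automatic. In particular, $\C$ is strict if $H^1(\gr^j)=0$ for all $j\ge1$.

\begin{lemm}\label{lift} Let $a\in H^0(\gr^j)$. If $\C$ is strict, or if $H^1(\gr^i)=0$
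for all $i>j$, then $a$ is the leading term of a natural covariant operator.
\end{lemm}

\begin{proof} Let $v\in\F^j$ represent $a$. Then $\delta v\in\F^{j+1}$. By assumption,
there is $v'\in\F^{j+1}$ with $\delta(v-v')\in\F^{j+2}$. We repeat this step. The process
ends since $\C^1$ is finite-dimensional and $\bigcap\F^i=0$.
\end{proof}

So the main theorems will follow from the strictness of $\C$. We use three operations on
these complexes.

First, composition with natural covariant linear operators, on the target or on a source,
is a filtered chain map. If a complex is a filtered retract of a strict complex, then it
is clearly strict.

Second, for irreducible $E$, let $E^\dagger$ be the tensor product of $E^*$ and the
densities of weight $-n$. For compactly supported sections, the identity
\[
\int\langle f_0,c(f_1,\dots,f_d)\rangle\,dvol
=\int\langle c^t(f_0,f_1,\dots,f_{d-1}),f_d\rangle\,dvol
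\]
defines the transpose $c^t$. Since $\nabla I\subset I$, we obtain an isomorphism of
filtered complexes
\begin{equation}\label{transpose}
\C(E_1,\dots,E_d;E)\cong\C(E^\dagger,E_1,\dots,E_{d-1};E_d^\dagger).
\end{equation}

The third operation is the variation of the metric.

\begin{lemm}\label{variation} For irreducible bundles, there is a chain map
\[
T:\C(E_1,\dots,E_d;E)\to\C(E_1,\dots,E_d,\HH;E)
\]
with $T\F^j\subset\F^{j-1}$. On $H^p(\gr^j)$, it is induced by the homomorphism
\begin{equation}\label{polar}
S^j\V\to S^{j-1}\V\otimes\V\subset S^{j-1}\V\otimes\M(\HH)
\end{equation}
which is given by polarization.
\end{lemm}

\begin{proof} We regard $h\in\Gamma(\HH)$ as an endomorphism and set
$g_t=g(e^{th}\cdot,\cdot)$. As in \cite{BG}, we identify the orthonormal frames of $g$ and
$g_t$ by $e^{-th/2}$. Let $Tc$ be the derivative of $c(g_t)$ at $t=0$. The deformation and
the identification commute with conformal changes. Hence $T$ commutes with $\delta$.

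Since $T$ is a derivation, it maps $I^j$ into $I^{j-1}$. Modulo $I^j$, only the variations
of the generators of $I$ contribute. For $\ell\in\V$, we have $T\ell=\ell(h)$ modulo $I$.
Thus $T$ acts on the subcomplex \eqref{sub} by \eqref{polar}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Verma modules}\label{verma}

Let $\M_k=\M(\Lambda^k)$, and let $\Z_k$ be its quotient which is dual to the jets of
{\em closed} $k$-forms. Then $\Z_0=\CC$, and we set $\Z_{n+1}=0$. The Poincar\'e lemma gives
exact sequences
\begin{equation}\label{poincare}
0\to\Z_{k+1}\to\M_k\to\Z_k\to0,\qquad 0\le k\le n.
\end{equation}
On $\R^n$, tractor bundles are trivialized by their parallel sections. Hence
$\M(\Lambda^k\otimes F)=\M_k\otimes F^*$.

We recall two known results.

\begin{thm}[\cite{Kostant}, \cite{CSS}, \cite{CD}]\label{bgg} Let $F$ be a
finite-dimensional irreducible $\g$-module. Then $H^k(\g_+,F^*)=E_k(F)^*$ and
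$E_k(F)^\dagger=E_{n-k}(F^*)$. There are natural covariant linear operators
\[
L:\Gamma(E_k(F))\to\Gamma(\Lambda^k\otimes F),\qquad
\Pi:\Gamma(\Lambda^k\otimes F)\to\Gamma(E_k(F))
\]
with $\Pi L=\id$. On $\R^n$, they are chain maps between the BGG-complex and the twisted
de Rham complex. For $F=\g$, we have $E_1(\g)=\HH$, and the first BGG-operator is the
conformal Killing operator.
\end{thm}

In particular, $\M(E_k(F))$ is a direct summand of $\M_k\otimes F^*$. Moreover,
\begin{equation}\label{summand}
\V\subset\M(\HH)\quad\mbox{is a direct summand of}\quad
\Z_2\otimes\g^*\subset\M_1\otimes\g^*.
\end{equation}

\begin{thm}[\cite{Jantzen}, \cite{BC}]\label{structure} {\rm (i)} Let $E$ be irreducible
and not a BGG-bundle. Then either $\M(E)$ is simple, or there is an exact sequence
\[
0\to\M(\tilde E)\to\M(E)\to\mathsf L\to0,
\]
where $\M(\tilde E)$ and $\mathsf L$ are simple and $\dim\tilde E=\dim E$.

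{\rm (ii)} For odd $n$, the modules $\Z_0,\dots,\Z_n$ are simple.
\end{thm}

A derivation from Jantzen's sum formula is given in Section \ref{app}. Part (ii) fails for
even $n$; for instance, the critical power $\Delta^{n/2}$ generates a proper submodule of
$\Z_1$.

Let $X^\vee$ denote the contragredient dual of $X$. It has the same character as $X$, and
simple modules are isomorphic to their duals. We write $|K|^2=\sum_a(K^a)^2$.

\begin{lemm}\label{acyclic} Let $E$ be irreducible, and let $Y$ be any $\g$-module.
\begin{itemize}
\item[(a)] $H^p(\g_+,\M(E)^\vee\otimes Y)=0$ for $p\ge1$. The same holds for
$\M(E)\otimes Y$ if $E$ is generic.
\item[(b)] If $E$ is not a BGG-bundle, then $H^p(\g_+,\M(E)\otimes Y)=0$ for $p\ge2$. This
also holds for $p=1$ if $|K|^2$ is surjective on $Y$.
\end{itemize}
\end{lemm}

\begin{proof} As a $\g_+$-module, $\M(E)^\vee$ consists of the polynomials $u(z)$ on $\g_+$
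with values in a space of dimension $\dim E$, and $\g_+$ acts by differentiation. Its
action on $Y$ is locally nilpotent. The substitution $u(z)\mapsto e^zu(z)$, where $z$ acts
on $Y$, turns the action on the tensor product into differentiation alone. So (a) follows
from the polynomial Poincar\'e lemma. We also see that the invariants are the functions
$e^{-z}y$ with $y\in Y^{\oplus\dim E}$.

For (b), we may assume that $\M(E)$ is not simple. By Theorem \ref{structure}(i) and (a),
the modules $\M(E)\otimes Y$ and $\mathsf L\otimes Y$ have the same cohomology in positive
degrees. Duality gives the exact sequence
\[
0\to\mathsf L\to\M(E)^\vee\to\M(\tilde E)^\vee\to0.
\]
The last map is a square matrix $\sigma(\partial)$ of differential operators with constant
coefficients. By (a), the cohomology of $\mathsf L\otimes Y$ vanishes for $p\ge2$, and for
$p=1$ it is the cokernel of $\sigma(-K)$ on $Y^{\oplus\dim E}$. Since $\sigma(\partial)$ is
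onto, the polynomial $\det\sigma$ is not zero. It is homogeneous and rotation invariant.
Hence $\det\sigma(-K)$ is a non-zero multiple of a power of $|K|^2$. Cramer's rule now
shows that $\sigma(-K)$ is onto if $|K|^2$ is.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The obstruction groups in odd dimensions}\label{groups}

In this section and the next, $n$ is odd. By Theorem \ref{structure}(ii), the duals of the
sequences \eqref{poincare} are
\[
0\to\Z_k\to\M_k^\vee\to\Z_{k+1}\to0.
\]
Hence, by Lemma \ref{acyclic}(a), the connecting maps
\begin{equation}\label{shift}
\partial:H^p(\g_+,\Z_{k+1}\otimes Y)\to H^{p+1}(\g_+,\Z_k\otimes Y)
\end{equation}
are bijective for $p\ge1$ and onto for $p=0$.

For a $\g$-module $X$, we consider the spaces
\[
C^{p,m}(X)=\big(X\otimes\Lambda^p(\upsilon)\otimes\Lambda^m(dx)\big)^{\g_0}
\]
with the differentials $\delta=\sum\upsilon_aK^a$ and $d=\sum dx^aP_a$. Their sum is the
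differential of the relative Lie algebra cohomology of $(\g,\g_0)$. In particular, they
anticommute. Both are derivations for the product
$C(X)\times C(Y)\to C(X\otimes Y)$. Let $H^{p,m}(X)$ be the cohomology of $\delta$. Then
\[
H^{p,m}(X\otimes F)=H^p(X;\Lambda^m\otimes F).
\]
The central role is played by the element
\[
x=\sum\upsilon_a\,dx^a\in C^{1,1}(\CC).
\]
It represents the $1$-form $d\varphi$ and is closed for both differentials.

Let $\alpha_k\in H^{0,k}(\M_k)$ be the element which corresponds to the identity operator
on $k$-forms, and let $\zeta_k\in H^{0,k}(\Z_k)$ be its image. Then $d\zeta_k=0$, and the
inclusion $\Z_{k+1}\subset\M_k$ maps $\zeta_{k+1}$ to $d\alpha_k$.

We call a module {\em standard} if it has the form
\[
N=F\otimes N_1\otimes\dots\otimes N_r,
\]
where $F$ is finite-dimensional and each $N_i$ is one of the modules $\M_k$ and $\Z_k$. We
attach to it the graded vector space
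\[
\W(N)=F^\g\otimes\W(N_1)\otimes\dots\otimes\W(N_r),
\]
where $F^\g$ has degree $0$ and
\[
\W(\Z_k)=\CC\zeta_k,\qquad \W(\M_k)=\CC\alpha_k\oplus\CC\,d\alpha_k
\]
are graded by form degree. Multiplication maps $\W_m(N)$ to $H^{0,m}(N)$. The space $\W(N)$
has an obvious differential, and this map commutes with $d$.

\begin{thm}\label{basis} Let $N$ be standard, $p\ge1$ and $0\le m\le n$. Then the map
\[
\Phi_{p,m}:\W_{m-p}(N)\to H^{p,m}(N),\qquad \omega\mapsto x^p\omega
\]
is onto. It is bijective if $(p,m)\ne(1,n)$.
\end{thm}

\begin{proof} We use induction on $r$. Let $r=0$. If $F$ is irreducible and non-trivial,
then $H^{p,m}(F)=0$ by Kostant's theorem. For $F=\CC$, the differential $\delta$ vanishes.
The dilation forces $p=m$, and $\Lambda^p$ is irreducible since $n$ is odd. Thus the
invariants are the multiples of $x^p$. This proves the assertion for $r=0$.

Now assume that it holds for $N$. The case of $\Z_0\otimes N=N$ is trivial. So we first
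consider $\Z_k\otimes N$ with $k\ge1$. The map
\[
\partial^k:H^{0,k}(\Z_k)\to H^{k,k}(\CC)=\CC x^k
\]
is onto by \eqref{shift}, and its source is spanned by $\zeta_k$. Hence
$\partial^k\zeta_k=c_kx^k$ with $c_k\ne0$. Connecting maps commute with products by
cocycles. Therefore the isomorphism
\[
\partial^k:H^{p,m}(\Z_k\otimes N)\to H^{p+k,m}(N)
\]
maps $\zeta_kx^p\omega$ to $c_kx^{p+k}\omega$. Since $p+k\ge2$, the induction hypothesis
shows that $\Phi_{p,m}$ is bijective for $\Z_k\otimes N$.

Next, we consider $\M_k\otimes N$ and the exact sequence
\begin{equation}\label{three}
H^{p,m}(\Z_{k+1}\otimes N)\to H^{p,m}(\M_k\otimes N)\to H^{p,m}(\Z_k\otimes N).
\end{equation}
The right-hand group is spanned by the classes $\zeta_kx^p\omega$. These are the images of
the classes $\alpha_kx^p\omega$. The image of the left-hand group is spanned by the classes
$d\alpha_k\,x^p\omega$. Hence $\Phi_{p,m}$ is onto, and the second map in \eqref{three} is
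onto for all $p\ge1$. By the long exact sequence, the first map is then injective for
$p\ge2$. Thus $\Phi_{p,m}$ is bijective for $p\ge2$. Finally, for $m<n$, the relation
$x\,\Phi_{1,m}=\Phi_{2,m+1}$ shows that $\Phi_{1,m}$ is injective.
\end{proof}

The following consequence is the main tool.

\begin{corr}[{\bf Lefschetz property}]\label{lefschetz} Let $N$ be a direct summand of a
standard module, and let $m<n$. Then
\[
x:H^{1,m}(N)\to H^{2,m+1}(N)
\]
is bijective.
\end{corr}

In the top degree, we shall use the following substitute.

\begin{lemm}\label{top} Let $N$ be standard. Then the map
\[
H^{1,n}(\Z_2\otimes N)\to H^{1,n}(\M_1\otimes N)
\]
is injective.
\end{lemm}

\begin{proof} By Theorem \ref{basis}, every class on the left has the form
$\zeta_2x\omega$ with $\omega\in\W_{n-3}(N)$. Suppose that its image $d\alpha_1\,x\omega$
is a coboundary. We set $N'=\M_0\otimes N$ and multiply by $\alpha_0$. Then
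$d\alpha_1\,x\,\alpha_0\omega$ is a coboundary in $C^{\bullet,n}(\M_1\otimes N')$.

The module $\M_1$ is free over $U(\g_-)$. Hence integration by parts shows that
multiplication by $\alpha_1$ is an isomorphism
\[
C^{\bullet,n-1}(N')\to
C^{\bullet,n}(\M_1\otimes N')\,/\,dC^{\bullet,n-1}(\M_1\otimes N').
\]
It commutes with $\delta$ up to sign. Modulo the image of $d$, we have
\[
d\alpha_1\,x\,\alpha_0\omega\equiv\alpha_1\,x\,d(\alpha_0\omega).
\]
It follows that
\[
x\,(d\alpha_0\,\omega+\alpha_0\,d\omega)=0\quad\mbox{in}\quad H^{1,n-1}(N').
\]
But $\Phi_{1,n-1}$ is injective for $N'$. Thus $\omega=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorems \ref{main-A} and \ref{main-B}}\label{odd}

By Lemma \ref{lift}, it suffices to prove the following result.

\begin{thm}\label{strict} For odd $n$ and irreducible bundles, the complex
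$\C(E_1,\dots,E_d;E)$ is strict.
\end{thm}

We distinguish three cases.

\subsection{One of the bundles is not a BGG-bundle}\label{case-1}

We show that $H^1(\gr^j)=0$ for $j\ge1$.

Assume first that $E_1$ is not a BGG-bundle. By \eqref{summand}, the module $S^j\V\otimes\M$
is a direct summand of a module of the form $\Z_2\otimes\M(E_1)\otimes Y$. Now \eqref{shift}
and Lemma \ref{acyclic}(b) give
\[
H^1(\g_+,\Z_2\otimes\M(E_1)\otimes Y)\cong H^3(\g_+,\M(E_1)\otimes Y)=0.
\]

Next, assume that all sources are BGG-bundles and that the target is not. Then
$S^j\V\otimes\M$ is a direct summand of a standard module $N$. We apply \eqref{poincare} and
\eqref{shift} to each factor of $N$. This shows that every $\g_0$-type of $H^1(\g_+,N)$ occurs
in the cohomology of a finite-dimensional module. By Theorem \ref{bgg}, it is dual to a
BGG-bundle. Hence $H^1(N;E)=0$.

\subsection{The target is $E_m(F)$ with $m<n$}\label{case-2}

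From now on, the sources are BGG-bundles $E_{k_i}(F_i)$. By Theorem \ref{bgg}, the complex
with target $E_m(F)$ is a filtered retract of
\[
\C_m=\C(\Lambda^{k_1}\otimes F_1,\dots,\Lambda^{k_d}\otimes F_d;\Lambda^m\otimes F).
\]
So it suffices to prove that $\C_m$ is strict. We have
\[
H^p(\gr^j\C_m)=H^{p,m}(N_j),\qquad
N_j=S^j\V\otimes\bigotimes_i(\M_{k_i}\otimes F_i^*)\otimes F,
\]
and $N_j$ is a direct summand of a standard module.

\begin{lemm}\label{extend} Let $m\le n$. Then every class in $H^1(\gr^j\C_m)$ is represented
by a cocycle in $\F^j\C^1_m$.
\end{lemm}

\begin{proof} Let $\Omega_0\in H^{0,2}(\V\otimes\g)$ be the image of $\zeta_2\otimes\id$ under
the projection $\Z_2\otimes\g^*\to\V$. By Theorem \ref{basis}, we have
$H^{1,2}(S^i\V\otimes\g)=0$ for $i\ge2$, since the relevant space $\W$ has no elements of
degree $1$. By Lemma \ref{lift}, $\Omega_0$ is the leading term of a natural covariant
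$\g$-valued $2$-form $\Omega$.\footnote{It is a multiple of the tractor curvature. We do not
need this fact.}

Now we apply Theorem \ref{basis} to the standard module in which $S^j\V$ is replaced by
$(\Z_2\otimes\g^*)^{\otimes j}$, and we project to $N_j$. It follows that $H^{1,m}(N_j)$ is
spanned by the leading terms of the cochains
\begin{equation}\label{explicit}
d\varphi\wedge t(\underbrace{\Omega\wedge\dots\wedge\Omega}_{j}
\wedge\beta_1\wedge\dots\wedge\beta_d).
\end{equation}
Here $t:\g^{\otimes j}\otimes F_1\otimes\dots\otimes F_d\to F$ is a homomorphism of
$\g$-modules, and $\beta_i$ is either $f_i$ or its exterior derivative $d^\nabla f_i$ with
respect to the tractor connection. All factors in \eqref{explicit} are covariant. Hence
\eqref{explicit} is a cocycle in $\F^j$.
\end{proof}

\begin{lemm}\label{second} Let $m\le n$, and let $b\in\C_m^1$ satisfy $\delta b\in\F^j$. Then
the class of $\delta b$ in $H^2(\gr^j\C_m)$ vanishes.
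\end{lemm}

\begin{proof} Suppose that $b\in\F^i$ with $i<j$. Then $b$ defines a class in $H^1(\gr^i)$. By
Lemma \ref{extend}, we can subtract a cocycle and a coboundary from $b$ so that the result lies
in $\F^{i+1}$. This does not change $\delta b$. After finitely many steps, we have $b\in\F^j$,
and the assertion follows.
\end{proof}

Now let $m<n$, and let $v\in\C^0_m$ satisfy $\delta v\in\F^j$. Exterior multiplication by
$d\varphi$ maps $\C^p_m$ to $\C_{m+1}^{p+1}$. It preserves the filtration, commutes with
$\delta$ up to sign, and induces multiplication by $x$. Hence
\[
x\,[\delta v]=\pm[\delta(d\varphi\wedge v)]=0\quad\mbox{in}\quad H^{2,m+1}(N_j)
\]
by Lemma \ref{second}. Corollary \ref{lefschetz} gives $[\delta v]=0$. Thus $\C_m$ is strict.

\subsection{The target is $E_n(F)$}\label{case-3}

Let $E=E_n(F)$ and $\C=\C(E_1,\dots,E_d;E)$. By \eqref{transpose}, the complex
\[
\C'=\C(E_1,\dots,E_d,\HH;E)
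\]
is isomorphic to a complex with the target $\HH^\dagger=E_{n-1}(\g)$. Hence $\C'$ is strict by
the previous cases.

Let $v\in\C^0$ satisfy $\delta v\in\F^j$ with $j\ge1$. We apply the chain map $T$ of Lemma
\ref{variation}. Then $\delta(Tv)=T\delta v\in\F^{j-1}$, and the strictness of $\C'$ gives
\[
T[\delta v]=0\quad\mbox{in}\quad H^1(\gr^{j-1}\C').
\]
It remains to see that $T$ is injective on $H^1(\gr^j\C)$. The polarization
$S^j\V\to S^{j-1}\V\otimes\V$ is a split injection. So we have to show that
\begin{equation}\label{inj}
H^1(\V\otimes Y;E)\to H^1(\M(\HH)\otimes Y;E),\qquad Y=S^{j-1}\V\otimes\M,
\end{equation}
is injective. The module $Y$ is a direct summand of a standard module. By \eqref{ext} and
Theorem \ref{bgg}, the functor $H^1(\,\cdot\,;E)$ is a direct summand of
$H^{1,n}(\,\cdot\otimes F)$. Together with \eqref{summand}, this shows that \eqref{inj} is a
direct summand of a map as in Lemma \ref{top}. Hence it is injective, and $[\delta v]=0$.

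This completes the proof of Theorem \ref{strict}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{main-C}}\label{even}

Now $n\ge3$ is arbitrary. We show that $H^1(\gr^j)=0$ for all $j\ge1$. In case (a), this
follows from Lemma \ref{acyclic}(a). Case (b) rests on the following fact.

\begin{lemm}\label{cone} Let $Y=Y_1\otimes\dots\otimes Y_s$, where $s\ge2$ and each $Y_i$ is a
submodule of a generalized Verma module. Assume that $Y_1$ and $Y_2$ have no non-zero
finite-dimensional quotient. Then $|K|^2$ is surjective on $Y$.
\end{lemm}

\begin{proof} Each $Y_i$ has finite length. Hence its graded dual $Y_i^*$ is a finitely
generated module over the polynomial ring $U(\g_+)=\CC[\xi]$, where $\xi\in\CC^n$. The
varieties of its associated primes are invariant under rotations and dilations. So each of them
is the origin, the null cone or $\CC^n$.

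Suppose that the origin occurs. Then the elements of $Y_i^*$ which are killed by a power of the
ideal $(\xi)$ form a non-zero finite-dimensional subspace. This subspace is a $\g$-submodule.
Thus the origin does not occur for $i=1,2$.

We regard $Y^*=\bigotimes Y_i^*$ as a module over $\CC[\xi_1,\dots,\xi_s]$. Its associated
varieties are the products of those of the factors (\cite{Bourbaki}, Chapter IV, \S2, no.~6).
The transpose of $|K|^2$ is multiplication by
\[
q=\sum_a(\xi_1^a+\dots+\xi_s^a)^2.
\]
Each of the products contains a point where $\xi_1$ and $\xi_2$ are null, $\xi_1\cdot\xi_2\ne0$
and all other $\xi_i$ vanish. There we have $q\ne0$. Hence $q$ lies in no associated prime, and
it acts injectively on $Y^*$. This is equivalent to the assertion.
\end{proof}

Now assume that $E_1$ is not a BGG-bundle and that $E_2$ is not initial. A finite-dimensional
simple quotient $F^*$ of $\M(E_2)$ would give $E_2=E_0(F)$. So there is none. The same is true
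for $\V$, since its degrees are at least $2$, whereas the degrees of a finite-dimensional module
are symmetric about $0$. Thus, for $j\ge1$, Lemma \ref{cone} applies to
\[
Y=\V^{\otimes j}\otimes\M(E_2)\otimes\dots\otimes\M(E_d).
\]
Lemma \ref{acyclic}(b) gives $H^1(\g_+,\M(E_1)\otimes Y)=0$. Since $S^j\V$ is a direct summand
of $\V^{\otimes j}$, we obtain $H^1(\gr^j)=0$. Theorem \ref{main-C} now follows from Lemma
\ref{lift}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Further results and comments}\label{comments}

\subsection{Proof of the corollaries}

We use the result of \cite{ES} that an invariant {\em linear} operator between irreducible
bundles has a curved analog unless $n$ is even and the operator maps some $E_0(F)$ to $E_n(F)$.

The densities of weight $w$ form an initial bundle if and only if $w\in\N_0$. The only other
BGG-bundles among the densities are those with $w\in-n-\N_0$, and these are generic (see Section
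\ref{app}). Hence the multilinear components of degree $d\ge2$ of an operator as in Corollary
\ref{densities} are covered by Theorem \ref{main-C}. The linear components are covered by
\cite{ES}, and constant terms extend trivially. This proves Corollary \ref{densities}.

For Corollary \ref{actions}, we polarize $S$. After integration by parts, each multilinear
component has the form
\[
\int\langle f_0,D_0(f_1,\dots,f_d)\rangle\,dx
\]
with an invariant operator $D_0$. For odd $n$, it has a curved analog $D$ by Theorem
\ref{main-B}. For even $n$, we use Theorem \ref{main-C} if $d\ge2$ and \cite{ES} if $d=1$; the
case $d=0$ is trivial. We replace $D_0$ by $D$ and restore the original arguments. This gives the
required functional. \qed

\subsection{Self-adjointness}

If the multilinear form of $D_0$ is symmetric under a group of permutations, then we can average
the form of $D$ over this group. Thus, in all cases considered here, a formally self-adjoint
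polydifferential operator has a formally self-adjoint curved analog. A similar average preserves
invariance under reflections.

\subsection{Even dimensions}

The following examples illustrate Theorem \ref{main-C}.

\begin{ex} Let $n$ be even. The Ovsienko-Redou operators on two densities with weights outside
$\N_0$ have curved analogs of all orders. The construction in \cite{CLY} covers the orders up to
$n$.
\end{ex}

\begin{ex} Let $n$ be even and $2N>n$. We consider the invariant operator
\[
(u,\psi)\mapsto\psi\,\Delta^Nu
\]
on densities of weights $N-\frac n2$ and $w$. If the second bundle is generic, then this operator
has a curved analog, although $\Delta^N$ has none. For $w=0$, it has no curved analog. Indeed,
setting $\psi=1$ would contradict \cite{GH}.
\end{ex}

By \eqref{transpose}, the roles of the sources and of $E^\dagger$ can be exchanged in Theorem
\ref{main-C}. We do not decide the remaining cases in even dimensions. It would be interesting to
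know whether all obstructions there come from the linear long operators.

\subsection{Explicit formulas}

The proof of Lemma \ref{lift} is a finite algorithm. Each step requires the solution of a system
of linear equations, and the main theorems guarantee that these systems are solvable. However, the
method gives no closed formulas. Formulas of the type found in \cite{Juhl} are known for curved
Ovsienko-Redou operators \cite{CY}. Their extension to the operators constructed here is an open
problem.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix}\label{app}

Here we derive Theorem \ref{structure}. Let $r=\lfloor n/2\rfloor$. We describe $\M(E)$ by its
$\rho$-shifted highest weight
\[
\lambda=(a;b_1,\dots,b_r),\qquad a=\frac n2+w.
\]
The $b_i$ are all integers or all half-integers. They satisfy $b_1>\dots>b_r>0$ for odd $n$ and
$b_1>\dots>b_{r-1}>|b_r|$ for even $n$. The BGG-bundles correspond to the regular integral
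$\lambda$. The positive roots outside $\g_0$ are $e_0\pm e_i$ and, for odd $n$, also $e_0$.

Jantzen's formula \cite{Jantzen} states that the maximal submodule of $\M(E)$ is the first term of
a decreasing filtration $\M^i$ with
\begin{equation}\label{sum}
\sum_{i\ge1}\ch\M^i=\sum_\beta\chi(s_\beta\lambda).
\end{equation}
The sum runs over those of the above roots for which $\langle\lambda,\beta^\vee\rangle$ is a
positive integer. Here $\chi$ is the character of the generalized Verma module, extended as an
alternating function for the Weyl group of $\g_0$. If the right-hand side vanishes, then $\M(E)$ is
simple. This happens for the bundles $E_n(F)$, where the sum is empty. If the right-hand side is
the character of a simple module, then the maximal submodule is that simple module.

Let $E$ not be a BGG-bundle.
\begin{itemize}
\item Let $a-b_i\notin\mathbb Z$. Then the sum is empty, unless $n$ is odd and $2a$ is a positive
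integer. In that case, it equals $\chi(-a;b)$.
\item Let $n$ be odd and $a=0$, with integral $b$. Then all terms are singular for $\g_0$ and
vanish.
\item Let $|a|=|b_k|$. Then the roots $e_0\pm e_i$ with $i\ne k$ give singular terms, and the sum
vanishes for $a\le0$. For $a>0$ and odd $n$, the terms of $e_0+e_k$ and $e_0$ cancel. For $a>0$ and
even $n$, the sum equals $\chi(-a;b_1,\dots,b_{r-1},-b_r)$.
\end{itemize}
In both non-zero cases, the resulting module is simple by the same list, and it is induced from a
representation of the same dimension. This proves (i).

For (ii), let $n$ be odd. The module $\M_k$ has $a=\frac n2-k$, and $b$ consists of the numbers
$\frac n2,\frac n2-1,\dots,\frac12$ with $|a|$ omitted. The reflections in \eqref{sum} produce each
$\M_l$ with $l>k$ exactly once, with the sign $(-1)^{l-k-1}$. By \eqref{poincare}, the right-hand
side of \eqref{sum} therefore equals $\ch\Z_{k+1}$. For $k=n$, this shows that $\Z_n=\M_n$ is
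simple. If $\Z_{k+1}$ is simple, then it is the maximal submodule of $\M_k$, and $\Z_k$ is simple.
Descending induction on $k$ completes the proof.

\end{document}
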